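\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\e{\varepsilon}
\newcommand{\Hy}[1]{\mathbf{H#1}^\circ}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\mw}{mw}

\begin{document}
\title[Monge--Amp\`ere metrics on boundaries of polytopes]{Monge--Amp\`ere metrics on boundaries of polytopes\\ are smooth outside codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study optimal transport between the boundaries of two convex polytopes. For reflexive polytopes this problem produces the real Monge--Amp\`ere equation attached to a maximal degeneration of toric Calabi--Yau hypersurfaces. We prove that, whenever the pair is stable, the solution has the structure predicted by Gross--Wilson and Kontsevich--Soibelman. It defines a real analytic Monge--Amp\`ere metric on an integral affine manifold, the completion is homeomorphic to a sphere, and the singular set has Hausdorff codimension at least two. No symmetry is assumed and the dimension is arbitrary. The main tool is a polyhedral version of the stretch function from the near-field refractor problem.
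\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

Let $P,Q\subset\R^{d+1}$, $d\ge2$, be convex polytopes with nonempty interior, and put $X=\partial P$, $Y=\partial Q$. Facets of $P$ are denoted by $F$ and facets of $Q$ by $E$. Their outer normals are $n_F$ and $m_E$, and $\pi_F,\pi_E$ are the orthogonal projections along these normals. Faces are closed, and $G^\circ$ is the relative interior of a face $G$. A face of dimension $d-1$ is a \emph{ridge}, and the union of the ridges is the \emph{skeleton}.

Given probability measures $\mu$ on $X$ and $\nu$ on $Y$, let $\gamma$ be a coupling which maximizes $\int x\cdot y\,d\gamma$. By Kantorovich duality there are continuous functions $u$ on $X$ and $v$ on $Y$ such that
\begin{equation}\label{eq:D}
D(x,y):=u(x)+v(y)-x\cdot y\ge0,\qquad D=0\ \text{ on }\operatorname{spt}\gamma .
\end{equation}
We call $x\in X$ and $y\in Y$ \emph{partners} if $D(x,y)=0$. The following conditions will be used.
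\begin{itemize}
\item[$\Hy1$] The densities of $\mu,\nu$ with respect to surface measure lie between $\lambda$ and $1/\lambda$ for some $\lambda>0$.
\item[$\Hy2$] $\gamma(F\times E)=0$ whenever $m_E\cdot n_F=0$.
\item[$\Hy3$] The normals are primitive vectors of $\Z^{d+1}$ with $m_E\cdot n_F\le1$ for all $E,F$. The measures $\mu,\nu$ are multiples of the lattice measure $\vol$, which is $\mathcal H^d/|n_F|$ on $F$ and $\mathcal H^d/|m_E|$ on $E$.
\end{itemize}

Condition $\Hy3$ implies $\Hy1$. It holds when $P$ is reflexive and $Q$ is its polar, and more generally when the facet normals of $Q$ are lattice points of the reflexive polytope $P$. Following Andreasson and Hultgren \cite{AH}, the pair is called \emph{stable} if an optimal coupling is concentrated on the products $F\times E$ with $m_E\cdot n_F=1$. They proved that stability is necessary and sufficient for solving the real Monge--Amp\`ere equation associated with the corresponding family of Calabi--Yau hypersurfaces. Under $\Hy3$, stability is equivalent to $\Hy2$, see Lemma \ref{lem:stable}. Note that $\Hy2$ is automatic if no two normals are orthogonal. For example, $P$ may be any coordinate box and $Q$ any polytope with normals $(\pm1,\dots,\pm1)$.

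Gross and Wilson \cite{GW} and Kontsevich and Soibelman \cite{KoS} conjectured that maximally degenerating Calabi--Yau manifolds of complex dimension $d$ collapse to a metric $d$-sphere. Outside a closed set of Hausdorff codimension at least two, this sphere should be an integral affine manifold, with metric given locally by $D^2\varphi$, where $\det D^2\varphi$ is constant. The solution of the transport problem is the candidate for this limit. Whether it has the predicted structure has, to our knowledge, remained open. We show that it does for every stable pair.

We proceed in three stages. In Section \ref{sec:prelim} we introduce the stretch function, and in Section \ref{sec:holder} we use it to prove the following result, in which no lattice appears.

\begin{theorem}\label{thm:1}
Assume $\Hy1$ and $\Hy2$. There is a homeomorphism $T:X\to Y$ such that $T$ and $T^{-1}$ are H\"older continuous and $Tx$ is a partner of $x$. Each $x$ has at most one other partner. On every closed facet $F$ the function $u$ is strictly convex and $C^{1,\alpha}$, with gradient $\pi_FT$. The exponents and constants depend only on $P,Q,\lambda$.

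If $\Hy1$ holds and $\Hy2$ fails, then $u$ is affine on a segment in an open facet.
\end{theorem}

For faces $G$ of $P$ and $G'$ of $Q$, let $\rk(G,G')$ be the rank of the scalar product as a pairing between their spaces of directions. Define the compact set
\begin{equation}\label{eq:Sigma}
\Sigma=\bigcup\big\{G\cap T^{-1}(G')\ :\ \dim G\le d-1,\ \dim G'\le d-1,\ \rk(G,G')\le d-2\big\},
\end{equation}
and put $M=X\setminus\Sigma$. In Section \ref{sec:affine} we construct affine charts on $M$.

\begin{theorem}\label{thm:2}
Assume $\Hy2$ and $\Hy3$. Then $\gamma=(\mathrm{id},T)_\#\mu$. The lattice structures of the open facets extend to an atlas on $M$ with transition maps in $GL(d,\Z)\ltimes\R^d$. In each chart, $u$ minus a suitable linear function on $\R^{d+1}$ is a real analytic convex solution $\varphi$ of
\[
\det D^2\varphi=\vol(Y)/\vol(X).
\]
The Hessians $D^2\varphi$ define a real analytic Riemannian metric $g$ on $M$.
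\end{theorem}

In Section \ref{sec:second} we bound the second derivatives of $u$ in the directions of a face, also at singular points. From this we deduce the main result in Section \ref{sec:completion}.

\begin{theorem}\label{thm:3}
Assume $\Hy2$ and $\Hy3$. Then $M$ is connected, and the identity of $M$ extends to a homeomorphism from the sphere $X$ onto the metric completion of $(M,g)$. In this metric $\Sigma$ is a finite union of Lipschitz images of compact subsets of $\R^{d-2}$. In particular $\mathcal H^{d-2}_g(\Sigma)<\infty$.
\end{theorem}

The last assertion of Theorem \ref{thm:1} shows that $\Hy2$ cannot be dropped. Our theorems concern the real Monge--Amp\`ere metric. We do not prove that the Calabi--Yau metrics converge to its completion in the Gromov--Hausdorff sense.

The method comes from the work of Karakhanyan and Sabra \cite{KaS} on near-field refractors. They describe a ray by its \emph{stretch function}, the length it travels before meeting the receiver. Through the second derivatives of this function, convexity of the receiver yields the Ma--Trudinger--Wang condition \cite{MTW}, and then local supports are global, as in \cite{Loe}. Our receiver is a polytope, so there is no curvature tensor to compute, and rays can graze whole facets. We therefore use the stretch function itself, to push convex subsets of $Q$ onto $Y$ without losing the support property. This gives the volume estimate of Lemma \ref{lem:return} and the comparison principle of Lemma \ref{lem:comp}.

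The real equation for toric hypersurfaces was first solved for the Fermat family, where $P$ is a simplex, by Li \cite{Li1} and by Hultgren, Jonsson, Mazzon and McCleerey \cite{HJMM}. Li \cite{Li2} treated polytopes without orthogonal normals, and \cite{AH} gave the general criterion. It is also shown in \cite{AH} that the position of the singular set depends on the solution, like a free boundary. For the simplex with symmetric measures, smoothness off an explicit set of codimension two and H\"older continuity of $T$ are known \cite{AH,AHJMM}. There the symmetry reduces the problem to Caffarelli's theory for convex domains \cite{Caf2}. Without symmetry, the local theory \cite{Caf1,Moo} gives smoothness in a facet only outside a set of vanishing $\mathcal H^{d-1}$ measure. It does not exclude singular segments of Pogorelov type crossing the facet.

For strictly convex hypersurfaces, the homeomorphism $T$ and the role of normal lines were found by Gangbo and McCann \cite{GM}. McCann and Sosio \cite{MS} proved local H\"older estimates on spheres, and the Ma--Trudinger--Wang condition for smooth convex hypersurfaces appears in \cite{KM}. Jeong and Kitagawa \cite{JK} used a synthetic form of it for nearby measures on one $C^1$ convex boundary. These results do not cover polytopes.

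\medskip
\noindent\textbf{List of Notations}
\begin{align*}
|A|&\quad d\text{-dimensional Hausdorff measure},\\
\mw(A)&\quad\text{mean width of }\conv A,\\
t_F,\ Z_F&\quad\text{stretch function and exit point, see \eqref{eq:stretch}},\\
Y_F&=\textstyle\bigcup\{E:\ m_E\cdot n_F>0\},\\
K_h(x)&=\{z\in Q:\ D(x,z)\le h\},\\
A_h(x)&\quad\text{the component of }Y\cap K_h(x)\text{ defined in Section \ref{sec:sections}},\\
B_F(A,h)&=\{\xi\in F:\ A\subset K_h(\xi)\}.
\end{align*}
Unless stated otherwise, $c,C$ are positive constants depending only on $P,Q,\lambda$.

\section{Preliminaries and the stretch function}\label{sec:prelim}

We assume $\Hy1$ from now on. Then every point of $X$ and of $Y$ has a partner, so the formulae
\[
u(\xi)=\max_{y\in Y}\big(\xi\cdot y-v(y)\big),\qquad v(z)=\max_{x\in X}\big(x\cdot z-u(x)\big)
\]
extend $u,v$ to convex Lipschitz functions on $\R^{d+1}$. All subgradients of $u$ lie in $Q$. We extend $D$ by \eqref{eq:D}. It is convex in each variable, and $D(x,z)\ge0$ if $x\in X$ or $z\in Y$. Moreover
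\begin{equation}\label{eq:four}
D(x',z)-D(x,z)=D(x',z')-D(x,z')+(x-x')\cdot(z-z').
\end{equation}
The hypotheses are symmetric in $P$ and $Q$. Thus every statement has a dual, obtained by exchanging the two polytopes.

\subsection{The stretch function}
Write $Q=\{z: m_E\cdot z\le c_E\text{ for all }E\}$. The ray from $z\in Q$ with direction $n_F$ leaves $Q$ at the point
\begin{equation}\label{eq:stretch}
Z_F(z)=z+t_F(z)n_F,\qquad t_F(z)=\min_{m_E\cdot n_F>0}\frac{c_E-m_E\cdot z}{m_E\cdot n_F}.
\end{equation}
The stretch function $t_F$ is concave and piecewise affine. The map $Z_F$ retracts $Q$ onto $Y_F$, and $Z_F(z)$ is a Lipschitz function of $\pi_Fz$. In particular $\pi_F$ is bi-Lipschitz on $Y_F$. The dual map $P\to X$, along $m_E$, is denoted by $Z_E$. If $m_E\cdot n_F>0$, then $Z_F$ fixes $E$ pointwise and $Z_E$ fixes $F$ pointwise.

\begin{lemma}\label{lem:stretch}
Let $x\in F$. For every $\xi\in X$ the function $D(\xi,\cdot)-D(x,\cdot)$ is affine and nondecreasing in the direction $n_F$. The function $D(x,\cdot)$ is nonincreasing in that direction.
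\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:four} and $(x-\xi)\cdot n_F\ge0$. Given $z$ and $t\ge0$, choose $\xi\in X$ with $D(\xi,z+tn_F)=0$. Then $-D(x,z+tn_F)\ge D(\xi,z)-D(x,z)\ge-D(x,z)$.
\end{proof}

\subsection{Sections}\label{sec:sections}
For $x\in X$ and $h\ge0$ the set $K_h(x)$ is compact and convex. By Lemma \ref{lem:stretch}, for each $F\ni x$ the set $Z_F(K_h(x))$ is a connected subset of $Y\cap K_h(x)$. These sets have a common point. Indeed, if $p$ is interior to $P$, then $(x-p)\cdot n_F>0$ for all $F\ni x$, so a maximizer of $(x-p)\cdot z$ on $K_h(x)$ is fixed by all these $Z_F$. Let $A_h(x)$ be the connected component of $Y\cap K_h(x)$ containing them. It increases with $h$, and
\begin{equation}\label{eq:A}
Y_F\cap K_h(x)\subset A_h(x),\qquad \pi_FA_h(x)=\pi_FK_h(x)\qquad\text{for }x\in F.
\end{equation}
Since $D(x,\cdot)$ is Lipschitz, $|\pi_FK_h(x)|>0$ and $\diam A_h(x)\ge ch$ for $0<h\le1$.

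For compact $A\subset Q$, the sets $B_F(A,h)$ are the sublevel sets on $F$ of the convex function $\max_{z\in A}D(\cdot,z)$. Suppose $h>0$ and $B_F(A,h)\neq\emptyset$. Contracting towards one of its points gives
\begin{equation}\label{eq:double}
|B_F(A,2h)|>0,\qquad |B_F(A,Lh)|\le L^d\,|B_F(A,2h)|\quad\text{for }L\ge1 .
\end{equation}

We recall two facts from convex geometry. First, if $K\subset\R^{d+1}$ is compact and convex, with centroid $c_K$ taken in its affine hull, then
\begin{equation}\label{eq:centroid}
\max_K\ell\le(d+2)\,\ell(c_K)\qquad\text{for every affine }\ell\ge0\text{ on }K.
\end{equation}
Second, mean width is comparable to diameter, and it is continuous and strictly increasing on compact convex sets. Hence, by scaling and compactness, if $A\subset A'$ and $\mw(A')\le(1+o(1))\mw(A)$, then $A'$ lies within distance $o(\mw(A))$ of $\conv A$.

\section{H\"older continuity of the transport}\label{sec:holder}

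In this section we assume $\Hy1$ and $\Hy2$. Theorem \ref{thm:1} will follow from the next estimate.

\begin{proposition}\label{prop:holder}
There is $\alpha\in(0,1]$ such that $\diam\pi_FK_h(x)\le Ch^\alpha$ for all facets $F$, all $x\in F$ and all $h>0$.
\end{proposition}

The proof rests on Lemmas \ref{lem:gain} and \ref{lem:return}. The first says that a section which hardly grows with $h$ is much larger than the set of points nearly in contact with all of it. The second gives the opposite inequality, possibly in another facet.

\subsection{Two volume estimates}
Put $C_0=4(d+2)$.

\begin{lemma}\label{lem:gain}
For every $R\ge1$ there is $\delta>0$ with the following property. Let $x\in F$, let $A\subset K_h(x)$ be compact, and put $r=\diam\pi_FA$. Suppose that $0<h\le\delta r$ and that $\pi_FK_{2h}(x)$ lies within distance $\delta r$ of $\pi_F\conv A$. Then
\[
R\,|B_F(A,2h)|\le C\,|\pi_FK_{C_0h}(x)|.
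\]
\end{lemma}

\begin{proof}
The facet $F$ contains a segment of length $c$ parallel to a diameter of $\pi_FA$. Hence, for one of its endpoints $x+e$, the function $z\mapsto e\cdot z$ oscillates by at least $cr$ on $A$. Let $z_0$ and $z_1$ be a minimum and a maximum point of this function on $A$. Put $s=Rh/r$ and $x_1=x+se$. For small $\delta$ we have $s\le1$, so $x_1\in F$.

We claim that $D(x_1,z_1)\le2h$. Let $y$ be a partner of $x_1$. By \eqref{eq:four},
\begin{equation}\label{eq:step}
D(x,y)+D(x_1,z_1)=D(x,z_1)+se\cdot(y-z_1).
\end{equation}
So $D(x,z)\le h+se\cdot(z-z_1)$ at $z=y$ and at $z=z_1$, and by convexity on $[z_1,y]$. For $z\in K_{2h}(x)$ our assumption gives
\[
se\cdot(z-z_1)\le R\delta|e|h\le h/2
\]
if $\delta$ is small. Thus $D(x,\cdot)$ never equals $2h$ on $[z_1,y]$. Therefore $y\in K_{2h}(x)$, and the claim follows from \eqref{eq:step}.

The convex set $S=\{\xi\in F:D(\xi,z_1)\le2h\}$ contains $B=B_F(A,2h)$ and the segment $[x,x_1]$. By \eqref{eq:four}, the function $\xi\cdot(z_1-z_0)$ oscillates by at most $4h$ on $B$. Along $[x,x_1]$ it increases by at least $cRh$. So this segment contains at least $cR$ points $\xi_i$ for which the sets $\frac12(B+\xi_i)\subset S$ are disjoint. Hence $|S|\ge cR|B|$.

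Let $x'\in S'=\frac12(c_S+S)$, and let $y'$ be a partner of $x'$. The affine function
\[
\ell=2h-D(\cdot,z_1)+D(\cdot,y')
\]
is nonnegative on $S$, and $\ell(c_S)\le2\ell(x')\le4h$. By \eqref{eq:centroid}, $D(x,y')\le\ell(x)\le C_0h$. Thus all partners of $S'$ lie in $K_{C_0h}(x)$. By $\Hy2$,
\[
c|S|\le\mu(S')\le\sum_{m_E\cdot n_F\ne0}\nu\big(E\cap K_{C_0h}(x)\big)\le C|\pi_FK_{C_0h}(x)|.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:return}
Let $x\in F$, $h>0$, $A=A_h(x)$, $z\in A$ and $0<\e\le\frac12$. Put $h'=C_0h/\e$. There are facets $E$ of $Q$ and $F'$ of $P$, with $m_E\cdot n_{F'}>0$, such that
\begin{itemize}
\item[(a)] $\dist(Z_F(z),E)\le C\e\diam A$;
\item[(b)] $\e^d|\pi_FK_h(x)|\le C|B_{F'}(A,h')|$;
\item[(c)] if $x\notin(F')^\circ$, then $A\subset A_{h'}(x')$ for some $x'$ in the relative boundary of $F'$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $K=\conv A\subset K_h(x)$, and set
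\[
K'=(1-2\e)z+\e c_K+\e K\subset K,\qquad V=Z_F(K')\subset A.
\]
We first show that, for $\xi\in X$ and $y\in V$,
\begin{equation}\label{eq:deep}
D(\xi,y)\le h\quad\Longrightarrow\quad A\subset K_{h'}(\xi).
\end{equation}
The affine function $\ell=h-D(x,\cdot)+D(\xi,\cdot)$ satisfies $\ell\ge D(\xi,\cdot)\ge0$ on $K$. Write $y=Z_F(z')$ with $z'\in K'$. By Lemma \ref{lem:stretch},
\[
\e\ell(c_K)\le\ell(z')\le\ell(y)\le2h,
\]
and \eqref{eq:deep} follows from \eqref{eq:centroid}.

We have $|V|\ge|\pi_FK'|=\e^d|\pi_FK_h(x)|$. Choose $E\subset Y_F$ with $|V\cap E|\ge c|V|$. Then (a) holds because $Z_F$ is Lipschitz. Let $N\subset X$ be the compact set of partners of points of $V\cap E$. By $\Hy2$,
\[
\nu(V\cap E)\le\sum_{m_E\cdot n_{F''}\neq0}\mu(N\cap F'')\le C|\pi_EN|.
\]
By the dual of Lemma \ref{lem:stretch}, $Z_E(N)\subset N$, and these two sets have the same projection along $m_E$. So some facet $F'$ with $m_E\cdot n_{F'}>0$ satisfies $|N\cap F'|\ge c|\pi_EN|>0$. Since $N\cap F'\subset B_{F'}(A,h')$ by \eqref{eq:deep}, we get (b).

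Finally, take partners $x''\in F'$ and $y\in V\cap E$. The map $Z_E$ fixes $x$ and $x''$, so $Z_E([x,x''])$ is a path in $X$ joining them. On this path $D(\cdot,y)\le h$, by convexity and the dual of Lemma \ref{lem:stretch}. If $x\notin(F')^\circ$, the path contains a point $x'$ of the relative boundary of $F'$. Then $A\subset K_{h'}(x')$ by \eqref{eq:deep}. Since $y\in E\subset Y_{F'}$, we have $y\in A_{h'}(x')$ by \eqref{eq:A}. The set $A$ is connected and contains $y$, so (c) follows.
\end{proof}

\subsection{Points of the skeleton}

\begin{lemma}\label{lem:skeleton}
There is $\alpha_0\in(0,1]$ such that $\diam A_h(x)\le Ch^{\alpha_0}$ for all $h>0$ and all $x$ in the skeleton.
\end{lemma}

\begin{proof}
Let $W(h)$ be the supremum of $\mw(A_h(x))$ over the skeleton. It is bounded and nondecreasing. By iteration, it suffices to find $k\ge2$, depending only on $P,Q,\lambda$, such that
\[
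W(kh)\ge(1+1/k)W(h)\qquad\text{for all }0<h\le1/k.
\]
Suppose that for each $k$ this fails, for some admissible data and some $h\le1/k$. Choose $x_0$ in the skeleton such that $A=A_h(x_0)$ satisfies $r:=\mw(A)\ge(1-1/k)W(h)$. We suppress the index $k$, let $k\to\infty$, and pass to subsequences when needed.

Since $W(kh)\ge ckh$, we have $h=o(r)$. For every fixed $L$ and every $x$ in the skeleton, $\mw(A_{Lh}(x))\le(1+o(1))r$. Consequently
\begin{equation}\label{eq:flat}
A\subset A_{Lh}(x)\quad\Longrightarrow\quad A_{Lh}(x)\text{ lies within distance }o(r)\text{ of }\conv A .
\end{equation}
After translation, $r^{-1}\conv A$ converges to a compact convex set $K_\infty$ of mean width one. Call $F$ \emph{good} if $\pi_FK_\infty$ is not a point. Since $x_0$ lies in two facets with nonparallel normals, it lies in a good facet $F_0$.

We next fix $z\in A$ and $\e$. If $K_\infty$ is not a segment, all facets are good, and we take any $z\in A$ and $\e=\frac12$. Suppose that $K_\infty$ is a segment with direction $\omega$. As $A$ is connected, we can choose $z\in A$ whose rescalings converge to the midpoint. If $m_E\cdot\omega\ne0$, then $\max_{y\in A}m_E\cdot(y-z)$ is at least a fixed multiple of $r$. Since $A\subset Q$, there is $c_1>0$, independent of $k$, such that for large $k$
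\begin{equation}\label{eq:vertical}
\dist(z,E)<c_1r\quad\Longrightarrow\quad m_E\cdot\omega=0 .
\end{equation}
In this case we take $\e$ to be a sufficiently small multiple of $c_1$.

Put $h_j=(C_0^2/\e)^jh$, and let $J$ be the number of facets of $P$. For $0\le j\le J$ we construct good facets $F_j$ and points $x_j\in F_j$ of the skeleton, such that $A\subset A_{h_j}(x_j)$ and the numbers $b_j=|B_{F_j}(A,2h_j)|$ satisfy
\begin{equation}\label{eq:chain}
b_j=o(b_{j+1})\qquad\text{for }j<J.
\end{equation}
Given $F_j$ and $x_j$, apply Lemma \ref{lem:return} at $x_j$, with height $C_0h_j$ and with $z,\e$ as above. It provides $E$, a facet $F_{j+1}$, and a point $x_{j+1}$ of its relative boundary with $A\subset A_{h_{j+1}}(x_{j+1})$. It also gives
\[
|\pi_{F_j}K_{C_0h_j}(x_j)|\le C\e^{-d}b_{j+1}.
\]
Since $F_j$ is good, $\diam\pi_{F_j}A$ is comparable to $r$. By \eqref{eq:A}, \eqref{eq:flat} and $h=o(r)$, Lemma \ref{lem:gain} applies with any fixed $R$ once $k$ is large. This proves \eqref{eq:chain}.

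We must still check that $F_{j+1}$ is good when $K_\infty$ is a segment. By \eqref{eq:flat}, the point $Z_{F_j}(z)$ lies within $o(r)$ of $\conv A$. As $n_{F_j}$ is not parallel to $\omega$, this forces $t_{F_j}(z)=o(r)$. Part (a) of Lemma \ref{lem:return} now gives
\[
\dist(z,E)\le C\e r+o(r)<c_1r.
\]
So $m_E\cdot\omega=0$ by \eqref{eq:vertical}. Since $m_E\cdot n_{F_{j+1}}>0$, the facet $F_{j+1}$ is good.

Two of the facets coincide, say $F_i=F_j$ with $i<j$. By \eqref{eq:double}, $b_i>0$ and $b_j/b_i$ is bounded independently of $k$. This contradicts \eqref{eq:chain}.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{prop:holder}]
By Lemma \ref{lem:skeleton} we may assume that $x\in F^\circ$. Put $r(h)=\mw(\pi_FK_h(x))$. We claim that there is $k\ge2$, depending only on $P,Q,\lambda$, such that for each $0<h\le1/k$
\begin{equation}\label{eq:alt}
r(kh)\ge(1+1/k)\,r(h)\qquad\text{or}\qquad r(h)\le kh^{\alpha_0}.
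\end{equation}
Suppose both inequalities fail along a sequence with $k\to\infty$, and let $A=A_h(x)$. Then $h=o(r(h))$, and Lemma \ref{lem:gain} gives $|B_F(A,2h)|=o(|\pi_FK_{C_0h}(x)|)$. Apply Lemma \ref{lem:return} with height $C_0h$ and $\e=\frac12$. If $F'=F$, part (b) contradicts \eqref{eq:double}. If $F'\ne F$, part (c) and Lemma \ref{lem:skeleton} give $r(h)\le Ch^{\alpha_0}$, again a contradiction.

Choose $\alpha\in(0,\alpha_0]$ with $k^\alpha\le1+1/k$. For $h\le1$, let $j\ge0$ be the first index for which either $k^jh>1/k$, or the second alternative in \eqref{eq:alt} holds at height $k^jh$. Then $r(h)\le k^{-j\alpha}r(k^jh)\le Ch^\alpha$. For $h>1$ the estimate is trivial.
\end{proof}

\subsection{Proof of Theorem \ref{thm:1}}
Decreasing $\alpha$, we may assume that Proposition \ref{prop:holder} and its dual hold with the same exponent. For every $F\ni x$ the set $\pi_FK_0(x)$ is a point. In particular $K_0(x)$ is a point when $x$ lies in the skeleton. Hence
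\begin{equation}\label{eq:T}
Tx=Z_F(z),\qquad z\in K_0(x),\quad F\ni x,
\end{equation}
does not depend on $z$ or $F$, and it is a partner of $x$.

For $x,x'\in F$, both $Tx$ and $Tx'$ lie in $Y_F\cap K_h(x)$ with $h=C|x-x'|$. So $|Tx-Tx'|\le C|x-x'|^\alpha$. Two nearby points $x,x'$ of different facets are within $C|x-x'|$ of a point common to both facets. Thus the estimate holds on all of $X$.

Let $T^*:Y\to X$ be the dual map. If $x\in F$, then $Tx$ lies in a facet $E$ with $m_E\cdot n_F>0$. Therefore $T^*Tx=Z_E(x)=x$. By symmetry $T^*=T^{-1}$.

For $x,x'\in F$ we have
\[
0\le u(x')-u(x)-(x'-x)\cdot Tx\le(x'-x)\cdot(Tx'-Tx),
\]
so $u\in C^{1,\alpha}(F)$ with gradient $\pi_FT$. This gradient is injective because $T(F)\subset Y_F$. If $u$ were affine on a segment of $F$, the image under $T$ of its midpoint would be a partner of all its points. By \eqref{eq:T}, $T$ would be constant there. So $u$ is strictly convex on $F$, and likewise $v$ is strictly convex on each $E$.

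The partners of $x$ are collinear. If there were three, the segment joining them would lie in a facet of $Q$, and $v$ would be affine on it. Hence there are at most two.

Finally, suppose that $\Hy2$ fails. Then there are partners $x\in F^\circ$ and $y\in E$ with $m_E\cdot n_F=0$. For small $t\ge0$ we have $x+tm_E\in F^\circ$, and $D(x+tm_E,y)=0$ by the dual of Lemma \ref{lem:stretch}. So $u$ is affine on this segment.\qed

\begin{corollary}\label{cor:components}
For $y\in Y$ and $h>0$, every connected component of $\{x\in X:D(x,y)\le h\}$ has diameter at most $Ch^\alpha$.
\end{corollary}

\begin{proof}
It suffices to bound the diameter of the part of this set in each facet $F$. Let $x_0,x_1$ be two points of that part, let $\bar x$ be their midpoint, and put $\bar y=T\bar x$. The affine function $h-D(\cdot,y)+D(\cdot,\bar y)$ is nonnegative at $x_0,x_1$ and at most $h$ at $\bar x$. Hence $D(x_i,\bar y)\le2h$. Choose $E\ni\bar y$ with $m_E\cdot n_F>0$. The dual of Proposition \ref{prop:holder} gives $|x_0-x_1|\le C|\pi_E(x_0-x_1)|\le Ch^\alpha$.
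\end{proof}

\section{The affine structure}\label{sec:affine}

From now on we assume $\Hy2$ and $\Hy3$. For a Borel set $V\subset E$ we have
\begin{equation}\label{eq:proj}
|n_F|\,|\pi_FV|=|m_E\cdot n_F|\vol(V),
\end{equation}
where $|n_F|$ is the Euclidean length. All facets in $Y_F$ have $m_E\cdot n_F=1$. So on $Y_F$ the measure $\nu$ is a constant multiple of the projected measure.

\subsection{Stability}
When there are no orthogonal normals, stability is due to Li \cite{Li2}. The proof below is a count of masses in the same spirit.

\begin{lemma}\label{lem:stable}
The coupling $\gamma$ is concentrated on the products $F\times E$ with $m_E\cdot n_F=1$, and $\gamma=(\mathrm{id},T)_\#\mu$.
\end{lemma}

\begin{proof}
Suppose that $a=-m_E\cdot n_F\ge1$. Let $\Gamma$ be the set of pairs of partners in $F^\circ\times E^\circ$, and let $N\subset F$ and $V\subset E$ be its projections. For $(x,y)\in\Gamma$ we have $Tx=y+tn_F$ with $t=t_F(y)>0$. By \eqref{eq:four},
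\[
D(x',Tx)=D(x',y)+t(x-x')\cdot n_F .
\]
So every partner $x'$ of $Tx$ lies in $F$. Then \eqref{eq:T} gives $Tx'=Tx$, that is, $x'=x$. Thus $T(N)=Z_F(V)$ receives mass only from $N$. It is disjoint from $V$, and $\nu(T(N))=a\,\nu(V)$ by \eqref{eq:proj}. This proves the first of the inequalities
\[
\mu(N)\ge\gamma(\Gamma)+a\,\nu(V),\qquad \nu(V)\ge\gamma(\Gamma)+a\,\mu(N),
\]
and the second is its dual. Adding them gives $\gamma(\Gamma)=0$.

Together with $\Hy2$, this shows that $\gamma$-almost every $(x,y)$ lies in some $F^\circ\times E^\circ$ with $m_E\cdot n_F=1$. There $y=Z_F(y)=Tx$.
\end{proof}

Let $U$ be the set of points $x$ such that $x\in F^\circ$ and $Tx\in E^\circ$ for some facets with $m_E\cdot n_F=1$. It has full measure. Hence $U$ is dense in $X$, and $T(U)$ is dense in $Y$.

\subsection{Charts}
Suppose that $m\cdot n_F=1$ for all facets $F$ through a point $x_0\in X$. Near $x_0$, the projection $X\to\R^{d+1}/\R m$ is then a bi-Lipschitz map onto an open set, and it sends $\mu$ to a constant multiple of Lebesgue measure. If $m\in\Z^{d+1}$, it identifies each lattice $\Z^{d+1}\cap n_F^\perp$ with $\Z^{d+1}/\Z m$. In that case we call the projection, followed by any linear isomorphism onto $\R^d$, a \emph{chart along $m$}. Charts on $Y$ are defined dually.

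\begin{lemma}\label{lem:charts}
Let $x_0\in M$ and $y_0=Tx_0$, and translate $P,Q$ so that $x_0=y_0=0$. There are charts $\xi$ at $x_0$ and $\eta$ at $y_0$ such that
\begin{equation}\label{eq:flatcost}
x\cdot y\ge\xi(x)\cdot\eta(y)\qquad\text{for }(x,y)\in X\times Y\text{ near }(0,0),
\end{equation}
with equality when $y=Tx$. The direction $m(x_0)$ of the chart $\xi$ can be chosen locally constant on the part of the skeleton lying in $M$.
\end{lemma}

\begin{proof}
By \eqref{eq:Sigma}, one of the following cases occurs.

\emph{Case I: $y_0\in E^\circ$.} By the density of $U$, $m_E\cdot n_F=1$ for all $F\ni x_0$. Take $\xi=\pi_Ex$ and $\eta=y$, both in $m_E^\perp$. Then \eqref{eq:flatcost} is an identity, and $m(x_0)=m_E$.

\emph{Case II: $x_0\in F^\circ$.} This is dual to Case I.

\emph{Case III: $x_0$ and $y_0$ are interior to ridges $F_1\cap F_2$ and $E_1\cap E_2$ whose pairing has rank $d-1$.} Denote the normals by $n_j$ and $m_i$, and put $a_{ij}=m_i\cdot n_j$. The rank condition says that the matrix $(a_{ij})$ is invertible. By the density of $U$ and $T(U)$, each row and each column contains an entry $1$. After relabelling, $a_{11}=a_{22}=1$. Put $\delta=1-a_{12}a_{21}\neq0$ and
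\[
\tilde m=(1-a_{21})m_1+(1-a_{12})m_2,\qquad\text{so that}\quad\tilde m\cdot n_1=\tilde m\cdot n_2=\delta .
\]

We claim that $\delta>0$. Otherwise $t\tilde m\in P$ for small $t>0$. The coefficients of $\tilde m$ are nonnegative, so $D(t\tilde m,y_0)=0$ by the dual of Lemma \ref{lem:stretch}. But $y_0$ lies in the skeleton, so $D(\cdot,y_0)$ has only one zero in $P$. This proves the claim.

The vector $m=\tilde m/\delta$ is the only one in $\operatorname{span}(m_1,m_2)$ with $m\cdot n_1=m\cdot n_2=1$. It is integral. Indeed, if $a_{12}a_{21}=0$, then $\delta=1$. If $a_{12}a_{21}<0$, then one of the two factors equals $1$, and $m$ is $m_1$ or $m_2$.

Let $x'$ be the projection of $x$ onto $\{n_1,n_2\}^\perp$ along $\operatorname{span}(m_1,m_2)$, and define $y'$ dually. Put
\[
s=x\cdot(n_2-n_1),\qquad r=(m_2-m_1)\cdot y,\qquad \xi=(x',s),\qquad\eta=(y',r/\delta),
\]
where $x'$ and $y'$ are written in dual bases. Then $\xi$ is a chart along $m$, and $\eta$ is a chart by symmetry. Write $s_\pm=\max(\pm s,0)$. Near the origin we have, on $X$ and on $Y$,
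\[
x\cdot n_1=-s_+,\quad x\cdot n_2=-s_-,\qquad m_1\cdot y=-r_+,\quad m_2\cdot y=-r_- .
\]
Inverting $(a_{ij})$, we find
\begin{align*}
x\cdot y&=x'\cdot y'+\delta^{-1}\big(s_+r_++s_-r_--a_{12}s_+r_--a_{21}s_-r_+\big)\\
&=\xi\cdot\eta+\delta^{-1}\big((1-a_{12})s_+r_-+(1-a_{21})s_-r_+\big).
\end{align*}
The last term is nonnegative. If $s_+r_-\ne0$, then $x\in F_2$ and $y\in E_1$, and the normals of these facets have product $a_{12}$. The same holds for $s_-r_+$ and $a_{21}$. So the last term vanishes at $(x,Tx)$ for $x\in U$, and by continuity for all $x$ near $x_0$. This proves \eqref{eq:flatcost}, with $m(x_0)=m$.

Local constancy is clear in Case I. In Case III, let $x$ be a nearby point of the skeleton. If $Tx\in E_1\cap E_2$, we get the same vector $m$. If $Tx\in E_i^\circ$, then $m(x)=m_i$ and $m_i\cdot n_1=m_i\cdot n_2=1$, so $m_i=m$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:2}}
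The first assertion is in Lemma \ref{lem:stable}. Take the charts $\xi$ of Lemma \ref{lem:charts} on sufficiently small domains, and write them in lattice bases. Near a point of an open facet, each chart is an integral affine function of the lattice coordinates of that facet. Near a point of the skeleton, any two charts are projections along the same vector. So the transition maps lie in $GL(d,\Z)\ltimes\R^d$.

Fix $x_0\in M$ and translate as in Lemma \ref{lem:charts}. Up to a constant, this replaces $u$ by $u-x\cdot y_0$. Define $\varphi$ on a small ball by $\varphi(\xi(x))=u(x)$. For $x$ and $\bar x$ near $x_0$,
\[
\varphi(\xi(x))\ge x\cdot T\bar x-v(T\bar x)\ge\xi(x)\cdot\eta(T\bar x)-v(T\bar x),
\]
with equality at $x=\bar x$. Thus $\varphi$ is convex, and $\eta\circ T\circ\xi^{-1}$ is a continuous injective selection of its subdifferential. So $\varphi$ is $C^1$ and strictly convex.

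Since $T_\#\mu=\nu$ and both measures have constant density in the charts, $\det D^2\varphi$ is a positive constant in the Aleksandrov sense. Strictly convex solutions of this equation are smooth \cite[Chapter 3]{Fig}, and hence real analytic by elliptic regularity. On an open facet, $\varphi$ differs from $u$ by an affine function, and \eqref{eq:proj} shows that the constant is $\vol(Y)/\vol(X)$ in lattice coordinates. The Hessians in different charts agree on the open facets, hence everywhere on their overlaps.\qed

\section{Second derivatives along a face}\label{sec:second}

The goal of this section is an estimate of Pogorelov type which remains valid at the points of $\Sigma$.

\begin{proposition}\label{prop:second}
Let $G$ be a face of $P$, let $x_0\in G^\circ$, and let $e$ be a unit vector parallel to $G$. Then $\partial_e^2u$ is bounded on the part of the open facets lying in some neighborhood of $x_0$.
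\end{proposition}

\subsection{A comparison principle}
Below, Hessians are taken inside the facets in Euclidean coordinates. For convex functions they exist almost everywhere.

\begin{lemma}\label{lem:comp}
Let $O\subsetneq X$ be open and nonempty. Let $\Psi$ be a convex function on $\R^{d+1}$ with all subgradients in $Q$, and suppose that $\det D^2\Psi>\det D^2u$ almost everywhere in $O$. Then $\Psi-u$ attains its maximum over $\overline O$ on $\partial O$.
\end{lemma}

\begin{proof}
Suppose not, and normalize the maximum to be $0$. Let $x\in O\cap F$ be a maximum point, let $z\in\partial\Psi(x)$, and put $y=Z_F(z)$. For $x'\in X$ near $x$,
\[
u(x')\ge\Psi(x')\ge u(x)+z\cdot(x'-x)\ge u(x)+y\cdot(x'-x).
\]
So $x$ is a local minimum point of $D(\cdot,y)$ on $X$. We show that this local support is global. Choose $E\ni y$ with $m_E\cdot n_F>0$. The path $x_s=Z_E((1-s)x+sT^{-1}y)$ starts at $x$, and $D(x_s,y)\le(1-s)D(x,y)$. Therefore $D(x,y)=0$, and $y=Tx$.

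The sets $O_\e=\{x\in O:\Psi-u>-\e\}$ shrink to the compact set of maximum points. By compactness and the previous paragraph, for small $\e$ the sets
\[
V_F=Z_F\big(\partial\Psi(O_\e\cap F^\circ)\big)
\]
satisfy $T^{-1}(V_F)\subset O$. If $y\in V_F$ arises from $x\in O_\e\cap F^\circ$, then $x$ maximizes $\xi\cdot y-\Psi(\xi)$ on $P$. With $x'=T^{-1}y$ we get
\[
\Psi(x')-\Psi(x)\ge y\cdot(x'-x)\ge u(x')-u(x).
\]
Hence $x'\in O_\e$. That is, $V_F\subset T(O_\e)$.

The sets $V_F$ overlap only in null sets. Indeed, let $y\in E^\circ\cap V_F\cap V_{F'}$ with $F\ne F'$. The two corresponding maximizers are distinct and fixed by $Z_E$, so they have different projections along $m_E$. Thus the convex function $\zeta\mapsto\max_{\xi\in P}(\xi\cdot\zeta-\Psi(\xi))$, restricted to $E$, is not differentiable at $y$.

Finally, $|\pi_FV_F|$ is the Monge--Amp\`ere measure of $O_\e\cap F^\circ$ for the function $\Psi|_F$. If $O_\e\cap F^\circ\neq\emptyset$, our assumption gives $|\pi_FV_F|>|\pi_FT(O_\e\cap F^\circ)|$. Both $V_F$ and $T(F)$ lie in $Y_F$, so \eqref{eq:proj} yields $\nu(V_F)>\mu(O_\e\cap F)$. Summing over $F$, we obtain $\nu(T(O_\e))>\mu(O_\e)$. This contradicts $T_\#\mu=\nu$.
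\end{proof}

\subsection{Proof of Proposition \ref{prop:second}}
We use a barrier whose Monge--Amp\`ere measure is concentrated on a superlevel set, a device familiar from Ko\l odziej's work \cite{Kol} on the complex equation.

Choose $r_0\le1$ so that every facet meeting $B(x_0,3r_0)$ contains $G$. For $0<\tau<r_0$ put
\[
\bar u(x)=\tfrac12\big(u(x+\tau e)+u(x-\tau e)\big),\qquad w=2\tau^{-2}(\bar u-u)\ge0 .
\]
Let $X_0=X\cap B(x_0,r_0)$. If $x\in X_0\cap F^\circ$, then $x\pm\tau e\in F^\circ$. Since $\det D^2u$ is constant on $F^\circ$, Minkowski's determinant inequality gives $\det D^2\bar u\ge\det D^2u$ almost everywhere in $X_0$. Since $u$ is Lipschitz, integration along lines parallel to $e$ gives $\int_{X_0}w\le C$.

Let $\beta=d/\alpha$ and $\rho(x)=r_0-|x-x_0|$. It suffices to bound $w\rho^\beta$ on $X_0$ independently of $\tau$. Let $x_1$ be a maximum point, and put $w(x_1)=2a>0$. Then
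\[
w\le2^{\beta+1}a\qquad\text{on }X\cap B(x_1,\rho(x_1)/2).
\]
Let $\ell(x)=x\cdot Tx_1-v(Tx_1)$ and $h=c\rho(x_1)^{1/\alpha}\le1$. Let $N$ be the component of $\{x\in X:u-\ell<h\}$ containing $x_1$. If $c$ is small, Corollary \ref{cor:components} gives $\overline N\subset B(x_1,\rho(x_1)/2)$. The open set $O=N\cap\{w>a\}$ contains $x_1$, and $|O|\le C/a$.

For each facet $F$ fix a $d$-dimensional disc in $Q$ parallel to $F$. If $F$ meets $O$, consider the Brenier potential \cite{Bre} which sends the uniform probability measure on $O\cap F$ to that on the disc. Extend it to $\R^{d+1}$ as a supremum of affine functions with slopes in the disc. By the Jacobian equation \cite{McC}, its Hessian determinant is at least $c/|O|$ almost everywhere in $O\cap F$. Let $b$ be the average of these functions, normalized by $b(x_0)=\ell(x_0)$. Then $b$ is convex, its subgradients lie in $Q$, and
\[
|b-\ell|\le C\ \text{ on }X,\qquad\det D^2b\ge ca\ \text{ a.e.\ in }O .
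\]
Hence, with $\sigma=C_1a^{-1/d}$ and $C_1$ large, $\det D^2(\sigma b)>\det D^2u$ almost everywhere in $O$.

We claim that $\sigma\ge c_2h$ for a small constant $c_2\in(0,1)$. This gives $a\le Ch^{-d}\le C\rho(x_1)^{-\beta}$, as required.

Suppose that $\sigma<c_2h$. Put $\Lambda=2^{\beta+1}a/h$, define $\theta\in(0,1)$ by $2\theta=\Lambda(1-\theta)\tau^2$, and set
\[
\Psi=(1-\theta)\bar u+\theta\big((1-\sigma)\ell+\sigma b\big).
\]
By Minkowski's inequality, $\Psi$ satisfies the assumptions of Lemma \ref{lem:comp} in $O$. The difference $\Psi-u$ is a positive multiple of
\[
\Phi=w-\Lambda(u-\ell)+\Lambda\sigma(b-\ell).
\]
If $c_2$ is small, the last term is at most $a/4$ in absolute value. So $\Phi(x_1)\ge7a/4$. At each point of $\partial O$ we have $w=a$ or $u-\ell=h$, and in both cases $\Phi\le5a/4$. This contradicts Lemma \ref{lem:comp}.\qed

\section{The metric completion}\label{sec:completion}

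We now prove Theorem \ref{thm:3}. By strict convexity,
\begin{equation}\label{eq:mono}
(x-x')\cdot(Tx-Tx')>0\qquad\text{for distinct }x,x'\text{ in one facet}.
\end{equation}
If $x,x'\in F^\circ$, the Cauchy--Schwarz inequality along $[x,x']$ gives
\begin{equation}\label{eq:length}
\dist_g(x,x')^2\le(x-x')\cdot(Tx-Tx').
\end{equation}

\subsection{The size of $\Sigma$}
Let $S=G\cap T^{-1}(G')$ be one of the sets in \eqref{eq:Sigma}. By the rank condition there are affine maps $L:G\to\R^{d-2}$ and $L':G'\to\R^{d-2}$ such that
\[
(x-x')\cdot(y-y')=(Lx-Lx')\cdot(L'y-L'y')\qquad\text{for }x,x'\in G,\ y,y'\in G'.
\]
As in Minty's parametrization of monotone sets \cite{Min}, put $\Theta(x)=Lx+L'Tx$ for $x\in S$. Then
\begin{equation}\label{eq:minty}
4\,(x-x')\cdot(Tx-Tx')\le|\Theta(x)-\Theta(x')|^2 .
\end{equation}
By \eqref{eq:mono}, $\Theta$ is a continuous injection of $S$ into $\R^{d-2}$. By invariance of domain, $\Sigma$ is therefore nowhere dense in every ridge. In particular $M$ is connected.

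Let $\overline M$ be the completion of $(M,g)$. By \eqref{eq:length}, the inclusion of $F^\circ$ extends to a continuous map $F\to\overline M$, which is the identity on $F\cap M$. The maps of two adjacent facets agree on a dense subset of their common ridge, hence on all of it. Any two facets containing a given face are joined by a chain of adjacent facets containing that face. We thus obtain a continuous map $\iota:X\to\overline M$. Its image is compact and dense, so it is onto.

Inequality \eqref{eq:length} extends to closed facets by continuity. Together with \eqref{eq:minty}, it shows that $\iota\circ\Theta^{-1}$ is Lipschitz on the compact set $\Theta(S)\subset\R^{d-2}$.

\subsection{Proof of Theorem \ref{thm:3}}
It remains to show that $\iota$ is injective. Suppose that $\iota(p)=\iota(q)$ with $p\ne q$. Then there are curves $\Gamma_j\subset M$, with $g$-lengths tending to zero, whose endpoints converge in $X$ to $p$ and $q$. We may assume that $\Gamma_j$ converges to a compact set $\Gamma\subset X$ in the Euclidean Hausdorff distance.

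Let $G$ be a face of largest dimension whose relative interior meets $\Gamma$, and take $x_0\in\Gamma\cap G^\circ$. Every point near $x_0$ lies in the relative interior of a face containing $G$. Hence $\Gamma\cap B(x_0,2r)\subset G$ for small $r<|p-q|/3$. For large $j$, the curve $\Gamma_j$ has a subarc in $\overline B(x_0,r)$ which joins a point tending to $x_0$ to the sphere $\partial B(x_0,r)$. Along a subsequence, the second endpoints converge to a point $x_1\in G$ with $|x_1-x_0|=r$.

For $e$ parallel to $G$, the function $e\cdot T$ is locally Lipschitz on $M$, by the proof of Theorem \ref{thm:2}. In the open facets near $x_0$ it equals $\partial_eu$, so
\[
|d(e\cdot T)|_g^2=(D^2u\,e)\cdot(D^2u)^{-1}(D^2u\,e)=\partial_e^2u .
\]
Apply Proposition \ref{prop:second} to a basis of the directions of $G$. If $r$ was chosen small enough, the right side is bounded in $B(x_0,2r)$ for each such $e$. The variation of $e\cdot T$ along our subarcs therefore tends to zero, and $e\cdot Tx_1=e\cdot Tx_0$. For $e=x_1-x_0$ this contradicts \eqref{eq:mono}.

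Thus $\iota$ is a continuous bijection from a compact space onto a metric space, and so it is a homeomorphism.\qed

\end{document}
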